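\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Equations for $(p,p)$-forms and balanced metrics]
{Monge-Amp\`ere equations for $(p,p)$-forms on Hermitian manifolds and balanced metrics with prescribed volume form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
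We solve the complex Monge-Amp\`ere equation for positive $(p,p)$-forms on every compact Hermitian manifold, for all $1\le p<n$ and with an arbitrary linear gradient term. George solved it for K\"ahler metrics. Our estimates hold for general concave functions of the eigenvalues, without the rank condition of George and Guan. Together with a convex integration argument, they show that for $2\le p\le n-1$, every smooth positive volume form lying below that of a positive $(p,p)$-form $\Omega$ is the volume form of some positive form $\Omega+\ddb\Theta$. The case $p=n-1$ proves the Calabi-Yau conjecture for balanced metrics.

\smallskip
\noindent{\em Mathematical Subject Classification (MSC2020):} 35J60, 32W20, 53C55, 58J05.
\end{abstract}

\maketitle

\section{Introduction}

Yau's theorem \cite{Yau} prescribes the volume form of a K\"ahler metric in a given class. A manifold with no K\"ahler metric may still carry closed positive forms of higher degree, and one can ask the same question for them. This paper answers it for $(p,p)$-forms on arbitrary compact complex manifolds.

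Let $(M,\omega)$ be a compact connected Hermitian manifold of dimension $n$. Fix $1\le p<n$ and put $N=\binom np$. A real $(p,p)$-form $\Omega$ has $N$ eigenvalues $\Lambda(\Omega)=(\Lambda_1,\dots,\Lambda_N)$ with respect to $\omega^p$. It is called \emph{positive} if all of them are positive, and then it has a volume form
\[
\mu_\Omega=(\Lambda_1\cdots\Lambda_N)^{\frac n{pN}}\,\frac{\omega^n}{n!},
\]
which does not depend on $\omega$. All forms and functions given as data are smooth. Let $B$ be any real linear bundle map from $1$-forms to real $(p,p)$-forms, and set
\[
\Omega_u=\Omega+\ddb u\wedge\omega^{p-1}+B(du).
\]

\begin{theorem}\label{thm-ma}
Let $(M,\omega)$ be a compact Hermitian manifold and $\Omega$ a positive $(p,p)$-form. For every $B$ and every $F\in C^\infty(M)$, there is exactly one pair $(u,b)\in C^\infty(M)\times\mathbb R$ such that
\begin{equation}\label{eq-ma}
\mu_{\Omega_u}=e^{F+b}\omega^n,\qquad \Omega_u>0,\qquad \sup_M u=0 .
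\end{equation}
\end{theorem}

For $B(du)=\operatorname{Re}(\sqrt{-1}\,\partial u\wedge\bar\partial\omega^{p-1})$ one has $\Omega_u-\Omega=\partial\gamma+\overline{\partial\gamma}$ with $\gamma=\frac{\sqrt{-1}}2\bar\partial u\wedge\omega^{p-1}$. So the volume form can be prescribed, up to a constant factor, in any Aeppli class containing a positive form.

George \cite{George} introduced \eqref{eq-ma} and proved Theorem \ref{thm-ma} for $\omega$ K\"ahler and $B=0$. For Hermitian $\omega$ and $B=0$, the cases $p=1$ and $p=n-1$ are due to Tosatti-Weinkove \cite{TW10,TW19}. Sz\'ekelyhidi-Tosatti-Weinkove \cite{STW} treated $p=n-1$ with gradient terms of a special structure, and thereby proved Gauduchon's conjecture. For general $p$, George-Guan \cite{GG} solved equations $f(\Lambda(\Omega_u))=\psi+b$ on Hermitian manifolds, allowing also some nonlinear gradient terms, under a rank condition on $f$. For the elementary symmetric function $\sigma_k$ their condition is $k\le pN/n$, so it excludes \eqref{eq-ma}.

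We need no rank condition. Let $\Gamma\subsetneq\mathbb R^N$ be an open symmetric convex cone containing the positive orthant. Following \cite{CNS,Sz}, let $f$ be a smooth symmetric function on $\Gamma$ such that
\begin{enumerate}
\item[(i)] $f$ is concave and all its first partial derivatives are positive;
\item[(ii)] $f\to-\infty$ at $\partial\Gamma$;
\item[(iii)] $f(t\Lambda)\to\sup_\Gamma f$ as $t\to\infty$, for each $\Lambda\in\Gamma$.
\end{enumerate}
A function $u$ is \emph{admissible} if $\Lambda(\Omega_u)\in\Gamma$ on $M$. Adapting \cite{Guan,Sz}, we call $\underline u\in C^\infty(M)$ a \emph{$\mathcal C$-subsolution for $\psi$} if, for every $x\in M$ and every nonzero $(1,0)$-covector $\theta$ at $x$, the eigenvalues of
\[
\Omega_{\underline u}+t\sqrt{-1}\,\theta\wedge\bar\theta\wedge\omega^{p-1}
\]
lie in $\{f>\psi(x)\}\subset\Gamma$ for all large $t$.

\begin{theorem}\label{thm-general}
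Let $\Omega$ be a real $(p,p)$-form on a compact Hermitian manifold, let $B$ be arbitrary, let $\psi\in C^\infty(M)$, and assume {\rm(i)--(iii)}. The equation
\begin{equation}\label{eq-general}
f(\Lambda(\Omega_u))=\psi+b
\end{equation}
has a solution $(u,b)$ with $u$ smooth and admissible if and only if, for some constant $c$, there exist both a $\mathcal C$-subsolution for $\psi+c$ and a smooth admissible $\overline u$ with $f(\Lambda(\Omega_{\overline u}))\le\psi+c$. The solution is unique if $\sup_Mu=0$.

In particular, let $f=\log\sigma_k$ on the G\aa rding cone $\Gamma_k$, for any $1\le k\le N$. If $\Lambda(\Omega)\in\Gamma_k$, then \eqref{eq-general} is solvable for every $\psi$.
\end{theorem}

For $(1,1)$-forms, a criterion of this type is due to Guo-Song \cite{GS}.

The main analytic step is the estimate $\sup|\nabla^2u|\le C(1+\sup|\nabla u|^2)$. Its form, and the shape of our test function, go back to Hou-Ma-Wu \cite{HMW}. We work with the largest eigenvalue of the real Hessian, as was done for $(1,1)$-forms in \cite{CTW,CHZ} and, with gradient terms, in \cite{HZ}. The difficulty for $(p,p)$-forms is that $\Omega_u$ and the Hessian cannot be diagonalized together. We diagonalize neither. Instead we apply concavity along a geodesic in a unitary frame rotating at a rate of our choice, and we test the Hessian on a vector field that turns correspondingly. All third-order terms then either cancel or combine into a single square.

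The second part of the paper concerns Bott-Chern classes. If $\Omega$ is closed, the natural deformation is $\Omega+\ddb(u\,\alpha^{p-1})$ for a Hermitian metric $\alpha$. For $p=n-1$ this is the form-type Calabi-Yau equation of Fu-Wang-Wu \cite{FWW}. It contains the term $u\,\ddb\alpha^{p-1}$, which has no sign, so Theorem \ref{thm-ma} does not apply.

\begin{theorem}\label{thm-bc}
Let $M$ be a compact complex manifold, $2\le p\le n-1$, and $\Omega$ a positive $(p,p)$-form. Let $\nu$ be a smooth volume form with $0<\nu\le\mu_\Omega$. Then there are a Hermitian metric $\alpha$ and a smooth function $u\ge0$ such that
\[
\widetilde\Omega=\Omega+\ddb(u\,\alpha^{p-1})>0\qquad\text{and}\qquad\mu_{\widetilde\Omega}=\nu .
\]
The metric $\alpha$ can be taken arbitrarily $C^1$-close to any given Hermitian metric.
\end{theorem}

A Hermitian metric $\omega_0$ is \emph{balanced} if $d\omega_0^{n-1}=0$ \cite{Mi}.

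\begin{corollary}\label{cor-balanced}
Let $\omega_0$ be a balanced metric on a compact complex manifold $M$ of dimension $n\ge3$. For every $F\in C^\infty(M)$ and every $b\le-\max_MF$, there is a balanced metric $\tilde\omega$ with
\[
[\tilde\omega^{n-1}]=[\omega_0^{n-1}]\in H^{n-1,n-1}_{\rm BC}(M,\mathbb R),\qquad \tilde\omega^n=e^{F+b}\omega_0^n .
\]
Hence every form in $c_1^{\rm BC}(M)$ is the Chern-Ricci form of a balanced metric in this class. If $c_1^{\rm BC}(M)=0$, every balanced class contains a Chern-Ricci flat balanced metric.
\end{corollary}

This is the Calabi-Yau conjecture for balanced metrics; see \cite{FWW} and \cite[Conjectures 4.1 and 4.2]{To}. It was proved in \cite{TW17} when $M$ admits a K\"ahler metric, and in \cite{STW} when $M$ admits an astheno-K\"ahler metric. Some upper bound on $\nu$ is necessary in Theorem \ref{thm-bc}. For powers of a K\"ahler class we find the exact range.

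\begin{corollary}\label{cor-kahler}
Let $(M,\omega)$ be a compact K\"ahler manifold and $2\le p\le n-1$. A smooth positive volume form $\nu$ is the volume form of a positive form $\omega^p+\ddb\Theta$ if and only if $\int_M\nu\le\int_M\omega^n/n!$.
\end{corollary}

To prove Theorem \ref{thm-bc}, we add rapid oscillations to a metric until $\Omega+\ddb\alpha^{p-1}$ is positive with volume form below $\nu$. This is convex integration in the sense of Nash and Gromov \cite{Gr}. That the volume can be lowered in a class was already seen on tori in \cite{FWW}. The constants $0$ and $1$ then serve as barriers for $u$, and our estimates give a solution between them. The choice of $\alpha$ is part of the argument: we do not decide whether the Fu-Wang-Wu equation is solvable, up to a constant factor, for every fixed $\alpha$.

\section{Preliminaries}

\subsection{\bf Matrix associated to a $(p,p)$-form:}
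Let $\theta_1,\dots,\theta_n$ be a coframe with $\omega=\sqrt{-1}\sum\theta_i\wedge\bar\theta_i$. Using increasing multi-indices of length $p$, write
\[
\Omega=p!\,(\sqrt{-1})^{p^2}\sum\Omega_{I\bar I'}\,\theta_I\wedge\bar\theta_{I'} .
\]
This identifies real $(p,p)$-forms with Hermitian endomorphisms of $E=\Lambda^pT^{1,0}M$, and $\omega^p$ with $\Id$. The eigenvalues of the endomorphism are $\Lambda(\Omega)$. Since $\det(\Lambda^pA)=(\det A)^{pN/n}$ for every $n\times n$ matrix $A$, the form $\mu_\Omega$ is independent of $\omega$. Also $\mu_{\omega^p}=\omega^n/n!$.

Let $g=\la\cdot,\cdot\ra$ be the Riemannian metric and $J$ the complex structure. We use $g$ to identify vectors with covectors, and bilinear forms with endomorphisms. The norm $|\cdot|$ of an endomorphism is its operator norm. An endomorphism $a$ of $TM$ commuting with $J$ acts on $E$ as a derivation, denoted $\rho(a)$. For a symmetric endomorphism $H$ of $TM$ put
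\[
\cR(H)=\frac1p\,\rho\Big(\frac{H-JHJ}2\Big).
\]
If $\frac12(H-JHJ)$ has eigenvalues $h_1,\dots,h_n$ on $T^{1,0}M$, then $\cR(H)$ has eigenvalues $\frac1p\sum_{i\in I}h_i$.

\begin{lemma}\label{lem-R}
We have $\cR(\Id)=\Id$ and $\tr\cR(H)=\frac N{2n}\tr H$, and $H\ge0$ implies $\cR(H)\ge0$. If $a$ is skew-symmetric and commutes with $J$, then $\rho(a)$ is skew-Hermitian and
\[
[\rho(a),\cR(H)]=\cR([a,H]),\qquad \rho(a)^*\rho(a)\le p^2\,\cR(a^ta).
\]
\end{lemma}

\begin{proof}
The first sentence follows from the formula for the eigenvalues. The commutator identity holds because $\rho$ is a Lie algebra homomorphism. If $a$ has eigenvalues $\sqrt{-1}\,a_i$ on $T^{1,0}M$, the last inequality reads $(\sum_{i\in I}a_i)^2\le p\sum_{i\in I}a_i^2$.
\end{proof}

\subsection{\bf Connection and commutation of derivatives:}
Let $\nabla$ be the Chern connection on the real tangent bundle, and $T$ its torsion. It preserves $g$ and $J$, so $\cR$ is parallel. In $\nabla^ku(w_1,\dots,w_k)$ the outermost derivative is in the direction $w_1$. The Ricci identity gives
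\begin{equation}\label{swap}
\nabla^ku(\dots,w,w',\dots)=\nabla^ku(\dots,w',w,\dots)-\nabla^{k-1}u(\dots,T(w,w'),\dots)+\cdots,
\end{equation}
where the omitted terms are linear in $\nabla u,\dots,\nabla^{k-2}u$, with bounded coefficients.

From now on $H$ denotes the symmetric part of $\nabla^2u$. The form $\ddb u\wedge\omega^{p-1}$ corresponds to $\cR(H)$. To cover all our theorems, we study the equation
\begin{equation}\label{pde}
\Phi(Z)=\psi,\qquad Z=Z[u]=X+uY+B(du)+\cR(H)\in\cK .
\end{equation}
Here $X,Y$ are fixed smooth Hermitian endomorphisms of $E$, $\cK=\{Z:\Lambda(Z)\in\Gamma\}$, and $\Phi(Z)=f(\Lambda(Z))$. The term $uY$ is needed only in Section \ref{sec-bc}.

\subsection{\bf Concavity and ellipticity of the operator:}
We use the following standard facts \cite{CNS}. The cone $\cK$ is convex, is stable under adding semipositive endomorphisms, and lies in $\{\tr Z>0\}$. The function $\Phi$ is smooth, concave and invariant under unitary conjugation. Its gradient $P=\Phi'(Z)$ is positive definite.

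Write $\la P,W\ra=\tr(PW)$ and $\cF=\tr P$. Define a symmetric endomorphism $G$ of $TM$ by
\[
\tr(GH')=\la P,\cR(H')\ra\quad\text{for all symmetric }H'.
\]
By Lemma \ref{lem-R}, $G>0$ and $\tr G=\cF$. Since $\cR(J^tH'J)=\cR(H')$, $G$ commutes with $J$. At a given point, write $G=\sum_{i=1}^{2n}e_i\otimes e_i$, so that $\sum|e_i|^2=\cF$. For a vector $\xi$ and an endomorphism $a$, set
\[
\|\xi\|^2=\sum_i\la\xi,e_i\ra^2=G(\xi,\xi),\qquad \|a\|^2=\sum_i|ae_i|^2=\tr(Ga^ta).
\]
The linearization of \eqref{pde}, without its zeroth-order term, is the elliptic operator
\[
Lw=\sum_i\nabla^2w(e_i,e_i)+\la P,B(dw)\ra .
\]

Let $a$ be as in Lemma \ref{lem-R}. Then $\tr(P\rho(a)^*\rho(a))\le p^2\|a\|^2$. By the Cauchy-Schwarz inequality, every Hermitian $W$ satisfies
\begin{equation}\label{commutator}
|\la P,[\rho(a),W]\ra|\le2\,|\tr(P^{1/2}W\rho(a)P^{1/2})|\le2p\,|W|\,\|a\|\sqrt\cF .
\end{equation}

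\subsection{\bf The subsolution condition:}
Our estimates assume that there are $\delta,R>0$ such that, for every unit tangent vector $e$ at every point,
\begin{equation}\label{sub}
Z_e:=X+uY-\delta\,\Id+R\,\cR(e\otimes e)\in\cK\qquad\text{and}\qquad\Phi(Z_e)\ge\psi+\delta .
\end{equation}
The endomorphism $\cR(e\otimes e)$ corresponds to a form $\sqrt{-1}\,\theta\wedge\bar\theta\wedge\omega^{p-1}$ with $\theta\ne0$. So if $Y=0$ and $0$ is a $\mathcal C$-subsolution for $\psi$, then \eqref{sub} follows from compactness of the unit sphere bundle.

By concavity, \eqref{sub} gives $\la P,Z_e-Z\ra\ge\delta$. That is,
\begin{equation}\label{Lu}
-Lu\ge\delta(1+\cF)-R\|e\|^2\qquad\text{for every unit vector }e .
\end{equation}
A constant is called \emph{uniform} if it depends only on $M,\omega,p,f,X,Y,B,\delta,R$ and on bounds for $|\psi|_{C^2}$ and $\sup|u|$.

\section{$C^0$ estimates}

We follow the method of B\l ocki \cite{Bl} and Sz\'ekelyhidi \cite{Sz}.

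\begin{proposition}\label{prop-C0}
Suppose $Y=0$. Let $u$ be a smooth solution of \eqref{pde} satisfying \eqref{sub}, with $\sup u=0$. Then $\sup|u|$ is bounded in terms of $M,\omega,p,X,B,\delta,R$.
\end{proposition}

\begin{proof}
The inequality $\tr Z>0$ reads $\tr H+\frac{2n}N\tr B(du)\ge-C$. The left side is a fixed linear elliptic operator applied to $u$. Apply the weak Harnack inequality \cite[Theorem 9.22]{GT} to $-u$ along chains of balls starting at a maximum point. This gives $\int_M|u|^q\le C$ for some fixed $q>0$.

Take coordinates $y$ on a unit ball centered at a minimum point of $u$, and put $w=u+\ve|y|^2$ with $\ve>0$ small. Let
\[
\mathcal P=\{|y|<1:\ D^2w\ge0,\ |Dw|\le\ve/2,\ w\le w(0)+\ve/2\}.
\]
If $|\xi|<\ve/2$, then $w-\xi\cdot y$ attains its minimum at an interior point. That point lies in $\mathcal P$, and $Dw=\xi$ there. Hence $c\,\ve^{2n}\le\int_{\mathcal P}\det D^2w$.

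On $\mathcal P$ we have $|Du|\le3\ve$, so $H=H_0+O(\ve)$, where $H_0\ge0$ is the endomorphism corresponding to $D^2w$. Fix $\ve$ so small that $Z\ge X-\delta\,\Id+\cR(H_0)$ on $\mathcal P$. If $H_0$ had a unit eigenvector $e$ with eigenvalue at least $R$, then $Z\ge Z_e$, and so $\Phi(Z)\ge\psi+\delta$. This is impossible. Thus $\det D^2w\le C$ on $\mathcal P$, and $\mathcal P$ has measure at least some $c'>0$. Since $u\le\inf u+\ve/2$ on $\mathcal P$, the bound on $\int|u|^q$ finishes the proof.
\end{proof}

\section{Second-order estimates}

\begin{theorem}\label{thm-C2}
Let $u$ be a smooth solution of \eqref{pde} satisfying \eqref{sub}. Then, with a uniform constant $C$,
\[
\sup_M|\nabla^2u|\le CK,\qquad K=1+\sup_M|\nabla u|^2 .
\]
\end{theorem}

Let $\lambda_1$ be the largest eigenvalue of $H$. From $\tr Z>0$ we get $\tr H\ge-C\sqrt K$. Hence $|\nabla^2u|\le C(\max(\lambda_1,0)+\sqrt K)$, and it suffices to show $\lambda_1\le CK$. On $\{\lambda_1>0\}$ consider
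\[
Q=\log\lambda_1+\vp(|\nabla u|^2)+\chi,\qquad \vp(s)=-\frac12\log\Big(1-\frac s{2K}\Big),\qquad\chi=e^{A(\sup u-u)}\ge1 .
\]
The uniform constant $A\ge1$ is chosen at the end. Until then, $C$ and $O(\cdot)$ do not depend on $A$. On $[0,K]$ we have $\frac1{4K}\le\vp'\le\frac1{2K}$ and $\vp''=2(\vp')^2$.

Let $Q$ attain its maximum at $x_0$, and put $\lambda=\lambda_1(x_0)$. Since $\vp+\chi$ is bounded in terms of $A$ and $\sup|u|$, it is enough to bound $\lambda/K$. So we may assume
\begin{equation}\label{large}
\lambda\ge A\chi(x_0)K .
\end{equation}
In particular $|\nabla^2u|\le C\lambda$ at $x_0$. All computations below are at $x_0$.

Let $v$ be a unit vector with $Hv=\lambda v$. Define a symmetric form $S$, an endomorphism $\tau$, and vectors $\xi,\zeta$ by
\[
S=\nabla_vH,\qquad \tau e=T(v,e),\qquad\la\xi,e\ra=\lambda^{-1}(\nabla_eH)(v,v),\qquad\zeta=A\chi\nabla u .
\]
By \eqref{swap}, $\nabla^3u$ is symmetric up to $O(\lambda)$. Passing from $\nabla^4u(e,e,v,v)$ to $\nabla^4u(v,v,e,e)$ takes four interchanges of $e$ with $v$. Therefore
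\begin{align}
(\nabla_eH)(v,w)&=S(e,w)+O(\lambda|e||w|),\qquad \nabla^2_{v,v}\,du=\lambda\xi+O(\lambda),\label{third}\\
(\nabla^2_{e,e}H)(v,v)&=(\nabla^2_{v,v}H)(e,e)+4S(e,\tau e)+O(\lambda|e|^2).\label{fourth}
\end{align}

Let $a$ be a skew-symmetric endomorphism of $T_{x_0}M$ that commutes with $J$ and has $|a|\le|\zeta|$. It is chosen in \S\ref{ss-choice}. By \eqref{large}, $|a|\sqrt K\le\lambda$. We collect errors in
\[
\cE=1+\cF+(\|a\|+\|\xi\|)\sqrt\cF .
\]

\subsection{Concavity in a rotating frame}

\begin{lemma}\label{lem-rot}
We have
\begin{align*}
\sum_i(\nabla^2_{v,v}H)(e_i,e_i)+\lambda\la P,B(\xi)\ra\ge{}&4\sum_iS(e_i,ae_i)-2\sum_iH(ae_i,ae_i)\\
&-2|a|\,\|a\|\,\|H\|-C\lambda\cE .
\end{align*}
\end{lemma}

\begin{proof}
Trivialize $E$ by parallel transport along the $\nabla$-geodesic $\gamma(t)$ with $\gamma'(0)=v$. Primes denote derivatives at $t=0$. Put $\hat a=\rho(a)$. By unitary invariance,
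\[
\Phi\big(e^{t\hat a}Z(t)e^{-t\hat a}\big)=\psi(\gamma(t)).
\]
Differentiating twice and using concavity gives
\begin{equation}\label{rot}
\big\la P,\ Z''+2[\hat a,Z']+[\hat a,[\hat a,Z]]\big\ra\ge-C .
\end{equation}
Write $Z=\cR(H)+W$, where $W=X+uY+B(du)$. By Lemma \ref{lem-R}, the contribution of $\cR(H)$ to the left side of \eqref{rot} is
\begin{multline*}
\tr\Big(G\big(\nabla^2_{v,v}H+2[a,S]+[a,[a,H]]\big)\Big)\\
=\sum_i\Big((\nabla^2_{v,v}H)(e_i,e_i)-4S(e_i,ae_i)+2H(ae_i,ae_i)+2\la He_i,a^2e_i\ra\Big).
\end{multline*}
Here $|\sum_i\la He_i,a^2e_i\ra|\le|a|\,\|a\|\,\|H\|$.

For the contribution of $W$, \eqref{third} gives $W''=\lambda B(\xi)+O(\lambda)$. Moreover $|W'|\le C\lambda$ and $|[\hat a,W]|\le C|a|\sqrt K\le C\lambda$. Apply \eqref{commutator} to the Hermitian endomorphisms $W'$ and $[\hat a,W]$. It shows that $W$ contributes $\lambda\la P,B(\xi)\ra+O(\lambda\cE)$, which proves the lemma.
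\end{proof}

\subsection{The largest eigenvalue}
Put $\beta=-a-\tau$. Choose a local vector field $V$ with $V(x_0)=v$ and $\nabla_eV=\beta e$ at $x_0$. The function
\[
\tilde\lambda=H(V,V)/|V|^2
\]
is smooth, satisfies $\tilde\lambda\le\lambda_1$, and equals $\lambda$ at $x_0$. So $\widetilde Q=\log\tilde\lambda+\vp+\chi$ has a local maximum at $x_0$.

\begin{lemma}\label{lem-eig}
We have $\nabla\log\tilde\lambda=\xi$ and
\[
L\log\tilde\lambda\ge-2\|a\|^2+4\sum_i\la v,ae_i\ra\la\xi,e_i\ra-\|\xi\|^2-\frac2\lambda|a|\,\|a\|\,\|H\|-C\cE .
\]
\end{lemma}

\begin{proof}
Write $\tilde\lambda-\lambda=(H-\lambda g)(V,V)/|V|^2$. Since $(H-\lambda g)(v,\cdot)=0$ at $x_0$, we get $\nabla\tilde\lambda=\lambda\xi$. For the same reason, second derivatives of $V$ do not appear in
\begin{align*}
\nabla^2_{e,e}\tilde\lambda={}&(\nabla^2_{e,e}H)(v,v)+4(\nabla_eH)(v,\beta e)\\
&+2H(\beta e,\beta e)-2\lambda|\beta e|^2-4\lambda\la v,\beta e\ra\la\xi,e\ra .
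\end{align*}
Insert \eqref{third} and \eqref{fourth}. The terms containing $S$ add up to $4S(e,\tau e+\beta e)=-4S(e,ae)$. In the second line we replace $\beta$ by $-a$, using $|\tau|\le C$ and $|H|\le C\lambda$. Summing over $e=e_i$ gives
\begin{align*}
L\tilde\lambda={}&\sum_i(\nabla^2_{v,v}H)(e_i,e_i)+\lambda\la P,B(\xi)\ra-4\sum_iS(e_i,ae_i)+2\sum_iH(ae_i,ae_i)\\
&-2\lambda\|a\|^2+4\lambda\sum_i\la v,ae_i\ra\la\xi,e_i\ra+O(\lambda\cE).
\end{align*}
Lemma \ref{lem-rot} bounds the first line from below. Finally, $L\log\tilde\lambda=\lambda^{-1}L\tilde\lambda-\|\xi\|^2$.
\end{proof}

\subsection{The choice of rotation}\label{ss-choice}
Take $a=a_0-a_0^t$, where
\[
a_0e=\tfrac12\big(\la\zeta,e\ra v+\la J\zeta,e\ra Jv\big).
\]
Then $a$ is skew-symmetric, commutes with $J$, and has $|a|\le|\zeta|$. Since $H^2\ge\lambda^2\,v\otimes v$,
\begin{equation}\label{vnorm}
\|v\|\le\|H\|/\lambda .
\end{equation}
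Put $m=|\zeta|\,\|H\|/\lambda$. Because $G$ commutes with $J$,
\[
\|a_0\|^2=\tfrac12\|\zeta\|^2,\qquad\|a_0^t\|^2=\tfrac12|\zeta|^2\|v\|^2\le m^2 .
\]
Also $\la v,a_0e\ra=\frac12\la\zeta,e\ra$. It follows that
\[
\|a\|\le\frac{\|\zeta\|}{\sqrt2}+m,\qquad4\sum_i\la v,ae_i\ra\la\xi,e_i\ra\ge2G(\zeta,\xi)-4m\|\xi\| .
\]
The leading terms in Lemma \ref{lem-eig} now form a square:
\[
L\log\tilde\lambda\ge-\|\zeta-\xi\|^2-C(\|\zeta\|+\|\xi\|)(m+\sqrt\cF)-C(1+\cF+m^2).
\]
The equation $\nabla\widetilde Q=0$ says that
\[
\eta:=\zeta-\xi=\vp'\,\nabla|\nabla u|^2 .
\]
Using $\|\xi\|\le\|\zeta\|+\|\eta\|$, Young's inequality and $\chi\ge1$, we obtain
\begin{equation}\label{Llog}
L\log\tilde\lambda\ge-2\|\eta\|^2-\chi^{-1}\|\zeta\|^2-C\chi(1+\cF+m^2).
\end{equation}

\subsection{Completion of the estimate}
By \eqref{swap}, we have $\nabla_e\,du=He+O(\sqrt K|e|)$ and $d|\nabla u|^2=2\nabla_{\nabla u}\,du+O(K)$. Two interchanges also give
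\[
\nabla^3u(e,e,\nabla u)=(\nabla_{\nabla u}H)(e,e)+O\big(\sqrt K\,|He||e|+K|e|^2\big).
\]
Differentiating \eqref{pde} in the direction $\nabla u$ yields
\[
\sum_i(\nabla_{\nabla u}H)(e_i,e_i)+\la P,B(\nabla_{\nabla u}\,du)\ra=O\big(K(1+\cF)\big).
\]
Combining these,
\[
L|\nabla u|^2\ge2\|H\|^2-C\sqrt{K\cF}\,\|H\|-CK(1+\cF)\ge\|H\|^2-CK(1+\cF).
\]
Since $\vp''=2(\vp')^2$, this gives
\begin{equation}\label{Lphi}
L\big(\vp(|\nabla u|^2)\big)\ge\frac{\|H\|^2}{4K}+2\|\eta\|^2-C(1+\cF).
\end{equation}
Next, \eqref{Lu} with $e=v$ and \eqref{vnorm} give
\begin{equation}\label{Lchi}
L\chi=-A\chi Lu+\chi^{-1}\|\zeta\|^2\ge A\chi\delta(1+\cF)-A\chi R\frac{\|H\|^2}{\lambda^2}+\chi^{-1}\|\zeta\|^2 .
\end{equation}
Add \eqref{Llog}, \eqref{Lphi} and \eqref{Lchi}, and use $m^2\le A^2\chi^2K\|H\|^2/\lambda^2$. We find
\[
0\ge L\widetilde Q\ge\Big(\frac1{4K}-\frac{CA^2\chi^3K+A\chi R}{\lambda^2}\Big)\|H\|^2+\chi(A\delta-C)(1+\cF).
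\]
Choose $A=1+C/\delta$. The last term is then positive, so the coefficient of $\|H\|^2$ is negative. Hence $\lambda\le C'K$ with $C'$ uniform. This proves Theorem \ref{thm-C2}.\qed

\section{Gradient estimates and existence of solutions}

The gradient bound comes from the blow-up argument of Dinew-Ko\l odziej \cite{DK}, together with Sz\'ekelyhidi's form of their Liouville theorem. We write $\lambda(h_{i\bar j})$ for the eigenvalues of the complex Hessian of $h$.

\begin{theorem}[{\cite[Theorem 20]{Sz}}]\label{liouville}
Let $\Gamma'\subsetneq\mathbb R^n$ be an open symmetric convex cone containing the positive orthant. Let $w$ be a bounded Lipschitz function on $\mathbb C^n$. Suppose that for every $C^2$ function $h$,
\begin{enumerate}
\item[(a)] $\lambda(h_{i\bar j})\in\overline{\Gamma'}$ at each local maximum of $w-h$;
\item[(b)] $\lambda(h_{i\bar j})\notin\Gamma'$ at each local minimum of $w-h$.
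\end{enumerate}
Then $w$ is constant.
\end{theorem}

\begin{theorem}\label{thm-est}
Let $u$ be a smooth solution of \eqref{pde} satisfying \eqref{sub}. Then $|u|_{C^2}$ is bounded by a uniform constant. For every $k$, $|u|_{C^k}$ is bounded in terms of the same data and finitely many derivatives of $\psi$.
\end{theorem}

\begin{proof}
Suppose the gradient is not uniformly bounded. Then there are solutions $u_j$ with right sides $\psi_j$, all obeying the same bounds, and points $x_j\to x$ with
\[
M_j=\sup|\nabla u_j|=|\nabla u_j|(x_j)\to\infty .
\]
Take coordinates near $x$ in which $g$ and $J$ are standard at $x$, and put $w_j(y)=u_j(x_j+y/M_j)$. By Theorem \ref{thm-C2}, the $w_j$ have a $C^2$ bound on balls of radii tending to infinity. A subsequence converges in $C^1_{\rm loc}$ to a bounded Lipschitz function $w$ on $\mathbb C^n$ with $|Dw(0)|=1$. In a local unitary frame,
\begin{equation}\label{rescale}
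M_j^{-2}Z[u_j](x_j+y/M_j)=\cR(D^2w_j(y))+o(1),
\end{equation}
locally uniformly in $y$.

Let $\Gamma'=\{\lambda\in\mathbb R^n:(\sum_{i\in I}\lambda_i)_{|I|=p}\in\Gamma\}$. This cone satisfies the hypotheses of Theorem \ref{liouville}. Moreover, $\cR(D^2h)\in\cK$ exactly when $\lambda(h_{i\bar j})\in\Gamma'$.

Suppose $w-h$ has a local maximum at $y_0$. Adding $|y-y_0|^4$ to $h$ makes it strict. Then $w_j-h$ has local maxima at points $y_j\to y_0$, where $D^2w_j\le D^2h$. By \eqref{rescale}, $\cR(D^2h(y_0))+s\,\Id\in\cK$ for every $s>0$. This gives (a).

Suppose $w-h$ has a local minimum at $y_0$ and $\cR(D^2h(y_0))\in\cK$. Pick $s>0$ with $Z_0=\cR(D^2h(y_0))-s\,\Id\in\cK$. In the same way we find, for large $j$, points at which $Z[u_j]\ge M_j^2Z_0$. By (iii), $\psi_j$ tends to $\sup_\Gamma f$ along these points. But the $\psi_j$ are bounded, and \eqref{sub} gives $\psi_j\le\sup_\Gamma f-\delta$. This contradiction gives (b).

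So $w$ is constant, which contradicts $|Dw(0)|=1$. The gradient is therefore uniformly bounded, and by Theorem \ref{thm-C2} so is the real Hessian.

By (ii), $Z$ now lies in a fixed compact subset of $\cK$. Extend $\Phi$ from this set by the minimum of its tangent affine functions. In local coordinates, $u$ then solves a concave, uniformly elliptic equation in $D^2u$, with Lipschitz dependence on the point. The Evans-Krylov theorem \cite[Chapters 6 and 8]{CC} gives a H\"older bound for $D^2u$. Schauder estimates give the rest.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm-general} and \ref{thm-ma}]
If $(u,b)$ solves \eqref{eq-general}, take $c=b$ and $\underline u=\overline u=u$. This proves necessity.

For sufficiency, replace $\Omega$ by $\Omega_{\underline u}$, so that $\underline u=0$. Put $\psi_0=\Phi(Z[\overline u])$ and $\psi_1=\psi+c$, so that $\psi_0\le\psi_1$. Consider
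\[
\Phi(Z[u_t])=(1-t)\psi_0+t\psi_1+b_t,\qquad\sup u_t=0,\qquad t\in[0,1].
\]
At $t=0$ it is solved by $\overline u-\sup\overline u$. Evaluating at a maximum and at a minimum of $u_t-\overline u$ gives $-\sup(\psi_1-\psi_0)\le b_t\le0$. Thus the right side is at most $\psi_1$, and \eqref{sub} holds with $\delta,R$ independent of $t$. By Proposition \ref{prop-C0} and Theorem \ref{thm-est}, the set of $t$ for which a solution exists is closed.

The operator $L$ has index zero on H\"older spaces. By the maximum principle its kernel consists of the constants, and its image contains no nonzero constant. So $(w,b)\mapsto Lw-b$ is onto, and the set of solvable $t$ is open. Hence there is a solution at $t=1$.

If $(u,b)$ and $(u',b')$ are two solutions, evaluating at the extrema of $u-u'$ gives $b=b'$. Since $\cK$ is convex, $u-u'$ then solves a linear elliptic equation without zeroth-order term, so it is constant.

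Now let $f=\log\sigma_k$ and $Z\in\cK$. If $W\ge0$ has rank one, then $\sigma_k(Z+tW)$ is affine in $t$ with positive slope. Hence $\sigma_k(Z+tW)\to\infty$ for every nonzero $W\ge0$. So if $\Lambda(\Omega)\in\Gamma_k$, we may take $\underline u=\overline u=0$ and $c$ large. The case $k=N$ is Theorem \ref{thm-ma}.
\end{proof}

\section{Prescribed volume forms in a Bott-Chern class}\label{sec-bc}

In this section $2\le p\le n-1$, and $\Omega$ is a positive $(p,p)$-form.

\subsection{\bf Lowering the volume form:}

\begin{lemma}\label{lem-wiggle}
Let $\alpha$ be a Hermitian metric with $\Psi=\Omega+\ddb\alpha^{p-1}>0$. Let $U'$ be a compact subset of a holomorphic chart $U$, and let $0<\kappa<1$. There are Hermitian metrics $\tilde\alpha$, arbitrarily $C^1$-close to $\alpha$, such that $\widetilde\Psi=\Omega+\ddb\tilde\alpha^{p-1}$ is positive and
\[
\mu_{\widetilde\Psi}\le2\mu_\Psi\ \text{ on }M,\qquad\mu_{\widetilde\Psi}\le2\kappa\,\mu_\Psi\ \text{ on }U'.
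\]
\end{lemma}

\begin{proof}
We view $(p,p)$-forms as matrices by means of $\alpha$. On $U$, choose a smooth $\alpha$-unitary coframe with $\theta_1$ proportional to $dz_1$. For a real $(1,1)$-form $\eta$, put
\[
\cA(\eta)=(p-1)\sqrt{-1}\,dz_1\wedge d\bar z_1\wedge\alpha^{p-2}\wedge\eta .
\]
Suppose $\eta$ is diagonal in such a coframe, with entries $\eta_i$. Then $\cA(\eta)$ is diagonal. Up to a common positive factor, its entries are $\sum_{i\in I\setminus\{1\}}\eta_i$ if $1\in I$, and $0$ otherwise. In particular $\cA(\alpha)$ is semipositive and nonzero, so $\tr(\Psi^{-1}\cA(\alpha))>0$.

\smallskip
\emph{Step 1: a circle of directions.} Since $n\ge3$, we can define, for $\vartheta\in\mathbb R$,
\[
\eta_\vartheta=\sqrt{-1}\Big(\cos\vartheta\,(\theta_2\wedge\bar\theta_2-\theta_3\wedge\bar\theta_3)+\sin\vartheta\,(\theta_2\wedge\bar\theta_3+\theta_3\wedge\bar\theta_2)\Big)-c_\vartheta\,\alpha .
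\]
The function $c_\vartheta$ on $U$ is determined by the condition $\tr(\Psi^{-1}\cA(\eta_\vartheta))=0$. It is linear in $(\cos\vartheta,\sin\vartheta)$, so $\int_0^{2\pi}\eta_\vartheta\,d\vartheta=0$.

We claim that $\cA(\eta_\vartheta)\ne0$. After a rotation of $\theta_2,\theta_3$, the form $\eta_\vartheta$ is diagonal, and its second and third entries differ by $2$. Since $p\le n-1$, there is $I''\subset\{4,\dots,n\}$ with $p-2$ elements. The entries of $\cA(\eta_\vartheta)$ at $\{1,2\}\cup I''$ and $\{1,3\}\cup I''$ are then different, which proves the claim.

\smallskip
\emph{Step 2: a loop of mean zero.} The eigenvalues of $\Psi^{-1}\cA(\eta_\vartheta)$ are real, have sum zero, and do not all vanish. So $\Psi+r\cA(\eta_\vartheta)$ is positive for $r\ge0$ in a bounded interval $[0,r_*)$. On this interval $\log\det(\Psi+r\cA(\eta_\vartheta))$ is strictly concave, has derivative zero at $r=0$, and tends to $-\infty$ at $r_*$. Hence there is a unique $r=r(x,\vartheta)\in(0,r_*)$ at which the volume form equals $\kappa\mu_\Psi$. It is $2\pi$-periodic in $\vartheta$, and smooth by the implicit function theorem.

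Introduce a new parameter $t$ by
\[
t=\frac1{\ell(x)}\int_0^\vartheta\frac{d\vartheta'}{r(x,\vartheta')},\qquad\ell(x)=\int_0^{2\pi}\frac{d\vartheta'}{r(x,\vartheta')},
\]
and put $\gamma(x,t)=r(x,\vartheta)\,\eta_\vartheta(x)$. This family of real $(1,1)$-forms is smooth and $1$-periodic in $t$. It satisfies
\[
\int_0^1\gamma\,dt=\frac1\ell\int_0^{2\pi}\eta_\vartheta\,d\vartheta=0 .
\]
So there is a smooth family $\Xi(x,t)$ of real $(1,1)$-forms, $1$-periodic in $t$, with $\partial_t^2\Xi=\gamma$.

\smallskip
\emph{Step 3: oscillation.} Take $\phi\in C_c^\infty(U)$ with $0\le\phi\le1$ and $\phi=1$ on $U'$. With $s=z_1+\bar z_1$, set
\[
\alpha_\ve=\alpha+\ve^2\phi(x)\,\Xi(x,s(x)/\ve).
\]
Then $|\alpha_\ve-\alpha|_{C^1}=O(\ve)$, so $\alpha_\ve$ is a Hermitian metric for small $\ve$. Moreover
\[
\ddb\alpha_\ve=\ddb\alpha+\phi\,\sqrt{-1}\,dz_1\wedge d\bar z_1\wedge\gamma(x,s/\ve)+O(\ve).
\]
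The form $\ddb\alpha_\ve^{p-1}$ is the sum of $(p-1)\alpha_\ve^{p-2}\wedge\ddb\alpha_\ve$ and a term involving only $\alpha_\ve$ and its first derivatives. Therefore, uniformly on $M$,
\[
\Omega+\ddb\alpha_\ve^{p-1}=\Psi+\phi\,\cA(\gamma(x,s/\ve))+O(\ve).
\]
By Step 2, the forms $\Psi+\phi\,\cA(\gamma(x,t))$, for $(x,t)\in M\times\mathbb R/\mathbb Z$, are a compact family of positive forms. Their volume forms are at most $\mu_\Psi$, and equal $\kappa\mu_\Psi$ over $U'$. So $\tilde\alpha=\alpha_\ve$ has the required properties for small $\ve$.
\end{proof}

\subsection{\bf Solving between two barriers:}

\begin{proposition}\label{prop-barrier}
Let $\alpha$ be a Hermitian metric with $\Psi=\Omega+\ddb\alpha^{p-1}>0$. Let $\nu$ be a smooth volume form with $\mu_\Psi\le\nu\le\mu_\Omega$ and $\mu_\Psi<\mu_\Omega$. Then there is a smooth $u$ with $0\le u\le1$ such that $\Omega+\ddb(u\,\alpha^{p-1})$ is positive and has volume form $\nu$.
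\end{proposition}

\begin{proof}
Use $\alpha$ as the background metric. Then $\Omega+\ddb(u\,\alpha^{p-1})=Z[u]$, with
\[
X=\Omega,\qquad Y=\ddb\alpha^{p-1},\qquad B(du)=2\operatorname{Re}(\sqrt{-1}\,\partial u\wedge\bar\partial\alpha^{p-1}).
\]
Let $\Phi=\log\det$ on the positive cone, and $\psi=\frac{pN}n\log(n!\,\nu/\alpha^n)$. We must solve $\Phi(Z[u])=\psi$. For $0\le t<1$, consider
\begin{equation}\label{path}
\Phi(Z[u])=\psi_t:=(1-t)\Phi(X+Y)+t\psi,\qquad Z[u]>0,\qquad u>0 .
\end{equation}
By hypothesis,
\begin{equation}\label{order}
\Phi(X+Y)\le\psi_t<\Phi(X).
\end{equation}
At $t=0$, $u=1$ is a solution.

\smallskip
\emph{Estimates.} Suppose a solution of \eqref{path} has maximum $u_*>1$. At a maximum point, $0<Z[u]\le X+u_*Y$, so $\Phi(X+u_*Y)\ge\psi_t$. Concavity and \eqref{order} give, at that point,
\[
\Phi(X+Y)\ge\Big(1-\frac1{u_*}\Big)\Phi(X)+\frac1{u_*}\Phi(X+u_*Y)>\psi_t,
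\]
which contradicts \eqref{order}. Thus $0<u\le1$. Consequently
\[
X+uY=(1-u)\Omega+u\Psi\ge c\,\Id
\]
for a fixed $c>0$. So \eqref{sub} holds with $\delta=c/2$ and a fixed large $R$. Theorem \ref{thm-est} bounds $u$ in every $C^k$, independently of $t\in[0,1)$.

\smallskip
\emph{Closedness.} By these bounds, solutions with $t_j\to t$ have a subsequence converging smoothly to some $u\ge0$ with $Z[u]>0$ and $\Phi(Z[u])=\psi_t$. At a zero of $u$ we would have $Z[u]\ge X$, and hence $\psi_t\ge\Phi(X)$. For $t<1$ this contradicts \eqref{order}, so $u>0$.

\smallskip
\emph{Openness.} The full linearization at a solution $u$ is $\mathcal Lw=Lw+\la P,Y\ra w$. By concavity and \eqref{order},
\[
\mathcal Lu=\la P,Z[u]-X\ra\le\Phi(Z[u])-\Phi(X)<0 .
\]
Suppose $\mathcal Lw=0$ and $w$ is positive somewhere. Put $q=\max(w/u)>0$. The function $qu-w$ is nonnegative and vanishes at some point, where $\mathcal L(qu-w)\ge0$. But $\mathcal L(qu-w)=q\,\mathcal Lu<0$. So $w\le0$, and likewise $-w\le0$. Thus $\mathcal L$ is injective. It has index zero, so it is invertible on H\"older spaces, and the implicit function theorem applies.

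\smallskip
Hence \eqref{path} is solvable for all $t<1$. Letting $t\to1$ along a subsequence gives the required solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-bc}]
Let $\omega$ be any Hermitian metric. Choose $\ve_0>0$ so small that $\Psi_0=\Omega+\ddb(\ve_0\omega)^{p-1}$ is positive. Cover $M$ by compact sets $U_1',\dots,U_k'$, each contained in a chart. Fix $\kappa\in(0,1)$ with $2^k\kappa\,\mu_{\Psi_0}<\nu$.

Starting from $\ve_0\omega$, apply Lemma \ref{lem-wiggle} to $U_1',\dots,U_k'$ in turn. At any point, each step multiplies the volume form by at most $2$, and one of the steps multiplies it by at most $2\kappa$. We obtain a metric $\alpha$, as $C^1$-close to $\ve_0\omega$ as we wish, with
\[
\Psi=\Omega+\ddb\alpha^{p-1}>0,\qquad\mu_\Psi\le2^k\kappa\,\mu_{\Psi_0}<\nu\le\mu_\Omega .
\]
Proposition \ref{prop-barrier} now gives a solution $u$. Replacing $(\alpha,u)$ by $(\alpha/\ve_0,\ve_0^{p-1}u)$ makes the metric $C^1$-close to $\omega$.
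\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-balanced}]
Apply Theorem \ref{thm-bc} with $p=n-1$, $\Omega=\omega_0^{n-1}$ and $\nu=e^{F+b}\omega_0^n/n!$. A positive $(n-1,n-1)$-form is the $(n-1)$-th power of a unique Hermitian metric \cite{Mi}, so $\widetilde\Omega=\tilde\omega^{n-1}$. This form is closed and lies in the Bott-Chern class of $\omega_0^{n-1}$. Also $\tilde\omega^n/n!=\mu_{\widetilde\Omega}=\nu$. The Chern-Ricci form of $\tilde\omega$ is $\operatorname{Ric}(\omega_0)-\ddb F$, and every form in $c_1^{\rm BC}(M)$ can be written in this way.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-kahler}]
Define $c>0$ by $\int_M\nu=c\int_M\omega^n/n!$. By \cite{Yau} there is a K\"ahler metric $\hat\omega=\omega+\ddb w$ with $\nu=c\,\hat\omega^n/n!$. The form $\hat\omega^p-\omega^p$ is $\ddb$-exact. If $c\le1$, apply Theorem \ref{thm-bc} to $\Omega=\hat\omega^p$.

Conversely, let $\Psi=\omega^p+\ddb\Theta$ be positive with $\mu_\Psi=\nu$. Let $\Lambda_1,\dots,\Lambda_N$ be its eigenvalues with respect to $\hat\omega^p$. By the arithmetic-geometric mean inequality,
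\[
\Psi\wedge\hat\omega^{n-p}=\frac{\Lambda_1+\dots+\Lambda_N}N\,\hat\omega^n\ge(\Lambda_1\cdots\Lambda_N)^{1/N}\hat\omega^n=c^{p/n}\hat\omega^n .
\]
The left side has integral $\int_M\hat\omega^n$ by Stokes' theorem. Hence $c\le1$.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{Bl} Z. B\l ocki, \emph{On the uniform estimate in the Calabi-Yau theorem, II}, Sci. China Math. 54 (2011), 1375--1377.

\bibitem{CC} L. Caffarelli and X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, Amer. Math. Soc., 1995.

\bibitem{CNS} L. Caffarelli, L. Nirenberg and J. Spruck, \emph{The Dirichlet problem for nonlinear second-order elliptic equations, III}, Acta Math. 155 (1985), 261--301.

\bibitem{CHZ} J. Chu, L. Huang and J. Zhang, \emph{Fully non-linear elliptic equations on compact almost Hermitian manifolds}, arXiv:2109.12566.

\bibitem{CTW} J. Chu, V. Tosatti and B. Weinkove, \emph{The Monge-Amp\`ere equation for non-integrable almost complex structures}, J. Eur. Math. Soc. 21 (2019), 1949--1984.

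\bibitem{DK} S. Dinew and S. Ko\l odziej, \emph{Liouville and Calabi-Yau type theorems for complex Hessian equations}, Amer. J. Math. 139 (2017), 403--415.

\bibitem{FWW} J. Fu, Z. Wang and D. Wu, \emph{Form-type Calabi-Yau equations}, Math. Res. Lett. 17 (2010), 887--903.

\bibitem{George} M. George, \emph{Complex Monge-Amp\`ere equation for positive $(p,p)$-forms on compact K\"ahler manifolds}, arXiv:2411.06497.

\bibitem{GG} M. George and B. Guan, \emph{Fully nonlinear parabolic equations of real forms on Hermitian manifolds}, arXiv:2411.10946.

\bibitem{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{Gr} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{Guan} B. Guan, \emph{Second-order estimates and regularity for fully nonlinear elliptic equations on Riemannian manifolds}, Duke Math. J. 163 (2014), 1491--1524.

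\bibitem{GS} B. Guo and J. Song, \emph{Sup-slopes and sub-solutions for fully nonlinear elliptic equations}, preprint, 2024.

\bibitem{HMW} Z. Hou, X.-N. Ma and D. Wu, \emph{A second order estimate for complex Hessian equations on a compact K\"ahler manifold}, Math. Res. Lett. 17 (2010), 547--561.

\bibitem{HZ} L. Huang and J. Zhang, \emph{Fully nonlinear elliptic equations with gradient terms on compact almost Hermitian manifolds}, arXiv:2112.02919.

\bibitem{Mi} M.-L. Michelsohn, \emph{On the existence of special metrics in complex geometry}, Acta Math. 149 (1982), 261--295.

\bibitem{Sz} G. Sz\'ekelyhidi, \emph{Fully non-linear elliptic equations on compact Hermitian manifolds}, J. Differential Geom. 109 (2018), 337--378.

\bibitem{STW} G. Sz\'ekelyhidi, V. Tosatti and B. Weinkove, \emph{Gauduchon metrics with prescribed volume form}, Acta Math. 219 (2017), 181--211.

\bibitem{To} V. Tosatti, \emph{Non-K\"ahler Calabi-Yau manifolds}, Contemp. Math. 644 (2015), 261--277.

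\bibitem{TW10} V. Tosatti and B. Weinkove, \emph{The complex Monge-Amp\`ere equation on compact Hermitian manifolds}, J. Amer. Math. Soc. 23 (2010), 1187--1195.

\bibitem{TW17} V. Tosatti and B. Weinkove, \emph{The Monge-Amp\`ere equation for $(n-1)$-plurisubharmonic functions on a compact K\"ahler manifold}, J. Amer. Math. Soc. 30 (2017), 311--346.

\bibitem{TW19} V. Tosatti and B. Weinkove, \emph{Hermitian metrics, $(n-1,n-1)$ forms and Monge-Amp\`ere equations}, J. Reine Angew. Math. 755 (2019), 67--101.

\bibitem{Yau} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978), 339--411.

\end{thebibliography}

\end{document}
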